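\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Harmonic maps into rationally connected manifolds]{The Dirichlet problem for harmonic maps into rationally connected K\"ahler manifolds and applications to minimal discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for harmonic maps from a compact bordered Riemann surface to a rationally connected manifold $N$, for example a Fano manifold, with an arbitrary K\"ahler metric. We prove that every nonconstant boundary value has energy minimizing extensions in at least two homotopy classes, and in infinitely many unless it is the trace of a holomorphic map from the double of the surface. This answers, for all these targets, the higher dimensional form of a question of Giaquinta--Hildebrandt. For projective spaces, Grassmannians and quadrics we determine exactly which classes contain a minimizer.

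Moreover, every smooth Jordan curve in $N$ which does not lie on a rational curve bounds infinitely many minimal discs, each of least area in its homotopy class. A neck analysis shows that the K\"ahler condition cannot be dropped: after an arbitrarily small conformal change of the Fubini--Study metric on $\CP^n$, $n\ge2$, an open set of boundary values has only one minimizing extension.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected Riemann surface with nonempty smooth boundary and let $(N,h)$ be a closed connected Riemannian manifold, isometrically embedded in $\R^L$ with second fundamental form $A$. The energy of a map $u:\Sigma\to N$ is
\[
E(u)=\frac12\int_\Sigma|\nabla u|^2 .
\]
Given a smooth map $\varphi:\partial\Sigma\to N$, a \emph{harmonic extension} of $\varphi$ is a smooth solution of
\[
-\Delta u=A(u)(\nabla u,\nabla u)\quad\text{in }\Sigma,\qquad u=\varphi\quad\text{on }\partial\Sigma .
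\]
We call it \emph{minimizing} if it has least energy in its homotopy class relative to $\partial\Sigma$. We write $D$ for the closed unit disc.

If $\varphi$ extends continuously to $\Sigma$, it has an extension of least energy by Morrey \cite{Mo}. If $\pi_2(N)=0$, every homotopy class contains a minimizer by Lemaire \cite{L2}. When $\pi_2(N)\ne0$, a minimizing sequence can lose spheres and leave its class; this splitting is described by Duzaar--Kuwert \cite{DK}. It can happen in all classes but one, since a constant map on $\partial D$ has only the constant harmonic extension \cite{L1}. Giaquinta--Hildebrandt \cite{GH} raised the question of a second solution for nonconstant boundary values in $S^2$. For this target the answer is known.

\begin{thm}[\cite{BC,J,K}; see also \cite{So,Q1}]\label{thm:known}
Let $\Sigma=D$ and let $N$ be the round two-sphere.
\begin{itemize}
\item[(i)] Every nonconstant $\varphi$ has minimizing extensions in at least two homotopy classes.
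\item[(ii)] The class of degree $d$ contains a minimizer unless $\varphi$ has a holomorphic extension of degree less than $d$ or an antiholomorphic extension of degree greater than $d$.
\end{itemize}
\end{thm}

Jost \cite{J} proved (i) for every metric on $S^2$. In higher dimensions, Benci--Coron \cite{BeC} found a second, min-max solution for the round sphere $S^n$, and Ji--Wang \cite{JW} studied the corresponding Plateau problem. We know of no earlier result covering all boundary values for a target such as $\CP^2$. The problem is the following.

\medskip
\textbf{For which targets of dimension greater than two does every nonconstant boundary value have a second harmonic extension, and which homotopy classes contain a minimizer?}
\medskip

To state our results we need some notation. Let $(N,J,h)$ be K\"ahler and $\omega=h(J\cdot,\cdot)$. In a holomorphic coordinate $z=x+iy$ on $\Sigma$ put $u_z=\frac12(u_x-Ju_y)$ and $u_{\bar z}=\frac12(u_x+Ju_y)$, and define
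\[
E'(u)=\int_\Sigma|u_z|^2dxdy,\qquad E''(u)=\int_\Sigma|u_{\bar z}|^2dxdy,\qquad \Omega(u)=\int_\Sigma u^*\omega .
\]
Then
\begin{equation}\label{eq:split}
E=E'+E'',\qquad \Omega=E'-E''.
\end{equation}
A \emph{rational curve} is a nonconstant holomorphic map $\CP^1\to N$, or its image. A projective manifold of positive dimension is \emph{rationally connected} if any two of its points lie on a rational curve. Such manifolds are simply connected, and they include all Fano manifolds \cite{Ca,KMM,Ko}. We denote by $\widehat\Sigma$ the Schottky double of $\Sigma$.

Our first result is the following.

\begin{thm}\label{thm:main}
Let $N$ be a rationally connected projective manifold with any K\"ahler metric, and let $\varphi:\partial\Sigma\to N$ be smooth.
\begin{itemize}
\item[(1)] If $\varphi$ has no holomorphic extension, then it has minimizing harmonic extensions $u_k$ with $E''(u_k)\to0$ and $\Omega(u_k)\to+\infty$. If it has no antiholomorphic extension, the same holds with $E'(u_k)\to0$ and $\Omega(u_k)\to-\infty$.
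\item[(2)] If $\varphi$ is not the restriction of a holomorphic map $\widehat\Sigma\to N$, then infinitely many homotopy classes contain a minimizing extension.
\item[(3)] If $\varphi$ is not constant, then at least two homotopy classes contain a minimizing extension.
\end{itemize}
\end{thm}

\begin{rem}
The boundary values excluded in (2) are real analytic; for $\Sigma=D$ they are the constants and the restrictions of rational curves to the unit circle. The exception is needed and the number two in (3) is optimal. Indeed, Guo--Huang--Huang--Lin--Wei \cite{GHHLW} proved that a small circle of latitude in $S^2$, traversed once at constant speed, has exactly two harmonic extensions. Every metric on $S^2$ is K\"ahler, so (3) contains Jost's theorem.
\end{rem}

More can be said under the following condition on a rationally connected manifold $N$.
\begin{itemize}
\item[(L)] The group $\pi_2(N)$ is infinite cyclic with a generator $\ell$, and for every $p\in N$ the tangent vectors at $p$ of rational curves of class $\ell$ span $T_pN$.
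\end{itemize}
This holds for projective spaces, Grassmannians and smooth quadrics of dimension at least three, with $\ell$ the class of a line. Put $a=\int_\ell\omega>0$ and fix a smooth extension $u_0$ of $\varphi$. The homotopy classes of extensions are then labelled by the \emph{degree}
\[
\deg u=\frac{\Omega(u)-\Omega(u_0)}{a}\in\Z .
\]
A holomorphic extension is unique if it exists. Let $d_+$ be its degree, and put $d_+=+\infty$ if there is none. Similarly, let $d_-$ be the degree of the antiholomorphic extension, or $-\infty$.

\begin{thm}\label{thm:degree}
Let $N$ satisfy {\rm(L)} and carry any K\"ahler metric. Then $\varphi$ has a minimizing extension of degree $d$ if and only if $d_-\le d\le d_+$.
\end{thm}

Our second aim is to find minimal discs. Let $\Gamma\subset N$ be a smooth oriented Jordan curve. A \emph{disc bounded by $\Gamma$} is a smooth map $D\to N$ whose restriction to $\partial D$ is a weakly monotone, orientation preserving parametrization of $\Gamma$. Homotopies are taken through such maps. The disc is \emph{minimal} if it is harmonic and weakly conformal; branch points are allowed.

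\begin{thm}\label{thm:plateau}
Let $N$ be a rationally connected projective manifold with any K\"ahler metric.
\begin{itemize}
\item[(1)] If $\Gamma$ does not lie on a rational curve, then it bounds a sequence of minimal discs whose areas tend to infinity. Each has least area in its homotopy class, and none is holomorphic or antiholomorphic.
\item[(2)] If $N$ satisfies {\rm(L)} and $\Gamma$ bounds no holomorphic or antiholomorphic disc, then every homotopy class contains a minimal disc of least area.
\end{itemize}
\end{thm}

On $S^2$ the metric plays no role in Theorem \ref{thm:known}(i). Our last result shows that this is a two-dimensional phenomenon.

\begin{thm}\label{thm:counter}
Let $n\ge2$, let $h$ be a K\"ahler metric on $\CP^n$, let $\Lambda$ be a line and let $p\notin\Lambda$. Let $\tilde h$ be a Riemannian metric with
\[
\tilde h\ge h\ \text{ everywhere},\qquad \tilde h=h\ \text{ on }\Lambda,\qquad \tilde h>h\ \text{ at }p .
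\]
There is $\delta>0$ such that every smooth $\varphi:\partial D\to(\CP^n,\tilde h)$ with
\begin{equation}\label{eq:small}
\sup_{\partial D}\dist(\varphi,p)^2+\int_{\partial D}|\varphi_\theta|^2d\theta<\delta
\end{equation}
has exactly one minimizing harmonic extension.
\end{thm}

\begin{rem}
One may take $\tilde h=(1+\varepsilon\chi)h$, where $\chi\ge0$ is a bump function at $p$ and $\varepsilon>0$ is arbitrarily small. For $h$ itself, every $\varphi$ which is not real analytic in $\partial D$ and has no holomorphic or antiholomorphic extension has a minimizer in every class. Theorem \ref{thm:counter} concerns minimizing extensions only. We do not decide whether a second, non-minimizing solution exists for every Riemannian metric on a simply connected target.
\end{rem}

There are two difficulties in the proof of Theorem \ref{thm:main}. First, we know nothing about the harmonic spheres of $N$ which are not holomorphic, so we cannot list the ways in which a minimizing sequence may split. We avoid this by minimizing $E''+tE'$ over all homotopy classes at once and letting $t\to0$. Second, we must show that the minimizers change class. For this we prove that $\inf E''=0$, by grafting many small rational curves. Lowering the energy with one bubble is the idea of \cite{BC,J}. Cancelling $\bar\partial u$ with many bubbles is due to Donaldson \cite{Do}, following Taubes' work on instantons. It was developed for holomorphic approximation by Gournay \cite{Go}, and related constructions on rationally connected varieties appear in \cite{DGX,HW}. We need only an elementary form of it, which we prove in full. For Yang--Mills connections on the four-ball, an alternative like Theorem \ref{thm:main}(2) is due to Isobe--Marini \cite{IM}.

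For Theorem \ref{thm:counter}, we must show that a harmonic disc cannot reach a distant sphere through a neck of small energy. The estimate has to be independent of the total energy, since all degrees are treated together. It comes from the Pohozaev identity.

The paper has three further sections. Section \ref{sec:energy} contains the energy estimates for grafted maps. In Section \ref{sec:min} we construct the minimizers and prove Theorems \ref{thm:main}, \ref{thm:degree} and \ref{thm:plateau}. In Section \ref{sec:neck} we carry out the neck analysis and prove Theorem \ref{thm:counter}.

\section{Energy estimates for grafted maps}\label{sec:energy}

In this section we set up the two boundary value problems and show that grafting rational curves makes $E''$ arbitrarily small. Here and in Section \ref{sec:min}, $N$ is a rationally connected projective manifold with a K\"ahler metric.

We let $\A$ denote either of the following classes:
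\begin{itemize}
\item[(D)] the maps in $W^{1,2}(\Sigma,N)$ with trace $\varphi$;
\item[(P)] the maps in $W^{1,2}(D,N)$ whose trace is a continuous, weakly monotone, orientation preserving parametrization of $\Gamma$. In this case $\Sigma=D$.
\end{itemize}
Since $N$ is simply connected, $\A$ contains maps which are smooth up to the boundary. Reversing the complex structure of $\Sigma$ exchanges $E'$ and $E''$ and changes the sign of $\Omega$. In case (P) this amounts to composing with $z\mapsto\bar z$ and reversing the orientation of $\Gamma$. Thus each statement about $E''$ has a \emph{mirror form} about $E'$.

We use the approximation theorem of Schoen--Uhlenbeck \cite[Section 4]{SU} in two forms. In case (D), smooth maps are strongly dense in $\A$. In both cases, every $u\in\A$ is a strong limit of maps in $\A$ which are smooth near a given compact subset of the interior. The functionals $E'$, $E''$ and $\Omega$ are continuous under strong convergence. By Stokes' theorem, $\Omega$ is constant on homotopy classes of smooth maps in $\A$.

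\begin{lem}\label{lem:compact}
Let $u_j\in\A$ have bounded energy. After passing to a subsequence, and in case {\rm(P)} composing with conformal automorphisms of $D$, the maps $u_j$ converge weakly to some $u\in\A$, and
\[
E'(u)\le\liminf_{j\to\infty}E'(u_j),\qquad E''(u)\le\liminf_{j\to\infty}E''(u_j).
\]
\end{lem}

\begin{proof}
We may assume that $u_j\to u$ weakly in $W^{1,2}$ and almost everywhere. In case (D) the trace is preserved. In case (P) we first impose a three-point condition. The traces are then equicontinuous by the Courant--Lebesgue lemma (see \cite[Chapter I]{St}), so $u\in\A$.

Extend $J$ by zero on the normal spaces of $N\subset\R^L$. The matrices $J(u_j)$ are bounded and converge almost everywhere to $J(u)$. Hence $(u_j)_z$ and $(u_j)_{\bar z}$ converge weakly in $L^2$ to $u_z$ and $u_{\bar z}$, and the inequalities follow.
\end{proof}

\begin{lem}\label{lem:regular}
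Suppose that $u\in\A$ has least energy among all $v\in\A$ with $\Omega(v)=\Omega(u)$. Then $u$ is smooth up to the boundary. In case {\rm(D)} it is a minimizing harmonic extension. In case {\rm(P)} it is a minimal disc of least area in its homotopy class. The hypothesis holds in particular if $E''(u)=0$ or $E'(u)=0$.
\end{lem}

\begin{proof}
Let $\Pi$ be the nearest point projection onto $N$ and let $\psi:\Sigma\to\R^L$ be smooth with compact support in the interior. For small $s$ we have $\Omega(\Pi(u+s\psi))=\Omega(u)$. This follows from Stokes' theorem if $u$ is smooth near the support of $\psi$, and by approximation in general. Thus $u$ is weakly harmonic. By H\'elein \cite{He} it is smooth in the interior. By Qing \cite{Q2} it is continuous up to the boundary, and smooth up to the boundary in case (D).

In case (P), composition with an orientation preserving diffeomorphism of $D$ preserves $\A$ and $\Omega$. So $u$ is stationary under all such reparametrizations, and is therefore weakly conformal \cite[Chapter I]{St}. It is smooth up to the boundary by Heinz--Hildebrandt \cite{HH}. Let $v$ be a smooth disc homotopic to $u$. Uniformizing the metric $v^*h+\varepsilon|dz|^2$ gives a reparametrization of $v$ whose energy is at most $\mathrm{Area}(v)+o(1)$ as $\varepsilon\to0$. Hence $\mathrm{Area}(u)=E(u)\le\mathrm{Area}(v)$.

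The last assertion follows from $E=\Omega+2E''=-\Omega+2E'$.
\end{proof}

The next lemma is the basic estimate. We write $D_r=\{|z|\le r\}$ and $\CP^1=\C\cup\{\infty\}$.

\begin{lem}\label{lem:graft}
Let $u\in\A$ be smooth near an interior point, and let $z$ be a holomorphic coordinate centred there. Put $p=u(0)$ and $b=u_{\bar z}(0)$. Let $f:\CP^1\to N$ be holomorphic with $f(0)=p$ and $f'(0)=v$. Then for all small $r>0$ there is $u_r\in\A$, equal to $u$ outside $D_r$, such that
\begin{align}
E''(u_r;D_r)&=\pi r^2|b-v|^2+O(r^{5/2}),\label{eq:graft1}\\
\Omega(u_r)&=\Omega(u)+\int_{\CP^1}f^*\omega .\label{eq:graft2}
\end{align}
\end{lem}

\begin{proof}
Identify a neighbourhood of $p$ with a ball in $\C^n$ by a holomorphic chart centred at $p$. In this chart put
\[
g(z)=u(z)-f(\bar z).
\]
Then $|g(z)|\le C|z|$ and $\partial g/\partial\bar z=b-v+O(|z|)$. Choose a cutoff function $0\le\eta\le1$ with $\eta=0$ for $|z|\le r^{3/2}$, $\eta=1$ for $|z|\ge2r^{3/2}$, and $|\nabla\eta|\le Cr^{-3/2}$. Define
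\[
u_r(z)=
\begin{cases}
f(r^2/z),& |z|\le r^{3/2},\\
f(r^2/z)+\eta(z)g(z),& r^{3/2}\le|z|\le r .
\end{cases}
\]
On the annulus $|r^2/z|\le r^{1/2}$, so the second line is defined in the chart and its values are $O(r^{1/2})$. On $|z|=r$ we have $r^2/z=\bar z$, so $u_r=u$ there. Thus $u_r$, extended by $u$, belongs to $\A$.

The map $u_r$ is holomorphic for $|z|<r^{3/2}$. On the annulus,
\[
\frac{\partial u_r}{\partial\bar z}=\eta\frac{\partial g}{\partial\bar z}+\frac{\partial\eta}{\partial\bar z}\,g .
\]
For $r^{3/2}\le|z|\le2r^{3/2}$ this is bounded, and contributes $O(r^3)$ to $E''$. For $2r^{3/2}\le|z|\le r$ it equals $b-v+O(r)$, and the metric at $u_r(z)$ differs from the metric at $p$ by $O(r^{1/2})$. This proves \eqref{eq:graft1}.

For $0\le s\le1$, consider the two maps $f(r^2/z)+s\eta g$ and $f(\bar z)+sg$ on $D_r$. They agree on $\partial D_r$, so they form a homotopy of Lipschitz spheres in $N$. The difference of their symplectic areas is therefore independent of $s$. At $s=1$ it is $\Omega(u_r)-\Omega(u)$. At $s=0$ it is
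\[
\int_{|\zeta|\ge r}f^*\omega+\int_{|\zeta|\le r}f^*\omega ,
\]
because $z\mapsto\bar z$ reverses orientation. This proves \eqref{eq:graft2}.
\end{proof}

Rational connectedness enters through the following fact:
\begin{equation}\label{eq:jet}
\begin{gathered}
\text{for all $p\in N$ and $v\in T_pN$ there is a holomorphic map}\\
\text{$f:\CP^1\to N$ with $f(0)=p$ and $f'(0)=v$.}
\end{gathered}
\end{equation}
Indeed, Hassett--Tschinkel \cite{HT} proved that a proper family over a smooth projective complex curve, with smooth rationally connected general fibre, has a section with any prescribed finite jets at finitely many points of good reduction. Apply this to $N\times\CP^1\to\CP^1$.

\begin{prop}\label{prop:zero}
We have $\inf_{\A}E''=0$.
\end{prop}

\begin{proof}
Fix $u\in\A$ which is smooth up to the boundary. Triangulate $\Sigma$ so that each closed triangle lies in a holomorphic chart, and measure discs and areas in a triangle by its chart. Let $M$ be the total area and let $M'$ be an upper bound for $|u_{\bar z}|^2$ in these charts.

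Let $\varepsilon>0$, and let $x$ be an interior point of a triangle. By \eqref{eq:jet} we can apply Lemma \ref{lem:graft} at $x$ with $v=b$. So on every sufficiently small disc centred at $x$ we can modify $u$, keeping its values on the boundary circle, so that $E''$ on this disc is at most $\varepsilon$ times its area. By Vitali's covering theorem, finitely many disjoint discs of this kind cover $\Sigma$ except for a set of area less than $\varepsilon$. Modifying $u$ on all of them gives $\tilde u\in\A$ with
\[
E''(\tilde u)\le\varepsilon M+\varepsilon M'. \qedhere
\]
\end{proof}

\section{Minimizers in homotopy classes: harmonic maps and minimal discs}\label{sec:min}

In this section we combine the estimates above with the direct method. We first treat general targets, and then those satisfying (L).

\begin{prop}\label{prop:seq}
Suppose that $\A$ contains no holomorphic map. Then there are maps $u_k\in\A$ satisfying the hypothesis of Lemma \ref{lem:regular}, with
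\[
0<E''(u_k)\to0,\qquad \Omega(u_k)\to+\infty .
\]
\end{prop}

\begin{proof}
For $0<t\le1$ define
\[
F_t=E''+tE'=\frac{1+t}{2}E-\frac{1-t}{2}\Omega .
\]
Since $F_t\ge tE$, a minimizing sequence for $F_t$ in $\A$ has bounded energy. By Lemma \ref{lem:compact}, $F_t$ attains its infimum over the whole of $\A$ at some map $u^t$. By the second expression for $F_t$, this map satisfies the hypothesis of Lemma \ref{lem:regular}.

For each fixed $v\in\A$,
\[
E''(u^t)\le F_t(u^t)\le E''(v)+tE'(v).
\]
Letting $t\to0$ and using Proposition \ref{prop:zero}, we get $E''(u^t)\to0$.

Suppose that $E(u^t)$ stays bounded along a sequence $t\to0$. Then Lemma \ref{lem:compact} gives $u\in\A$ with $E''(u)=0$. By Lemma \ref{lem:regular}, $u$ is a smooth holomorphic map, contrary to the assumption. Hence $E(u^t)\to\infty$, and $\Omega(u^t)=E(u^t)-2E''(u^t)\to+\infty$. Also $E''(u^t)>0$ by the assumption. Take $u_k=u^{1/k}$.
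\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Part (1) is Proposition \ref{prop:seq} and its mirror form, together with Lemma \ref{lem:regular}. Since $\Omega$ is constant on homotopy classes, the maps $u_k$ lie in infinitely many classes.

It remains to consider the case where $\varphi$ has both a holomorphic extension $u_+$ and an antiholomorphic extension $u_-$. Let $\iota$ be the antiholomorphic involution of $\widehat\Sigma$. The map which equals $u_+$ on $\Sigma$ and $u_-\circ\iota$ on $\iota(\Sigma)$ is continuous. It is holomorphic away from the analytic curve $\partial\Sigma$, and hence everywhere by Morera's theorem. This proves (2).

Both $u_+$ and $u_-$ are minimizing by Lemma \ref{lem:regular}. If $\varphi$ is not constant, then
\[
\Omega(u_+)=E(u_+)>0>-E(u_-)=\Omega(u_-),
\]
so they are not homotopic. This proves (3).
\end{proof}

For the Plateau problem, the reflection argument is replaced by the following lemma.

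\begin{lem}\label{lem:rational}
If $\Gamma$ bounds a holomorphic disc $u_+$ and an antiholomorphic disc $u_-$, then $\Gamma$ lies on a rational curve.
\end{lem}

\begin{proof}
The integral current $T=(u_+)_*[D]+\big(-(u_-)_*[D]\big)$ has no boundary, and both summands are positive of bidimension $(1,1)$. By King's theorem \cite{Ki}, a closed positive integral current of this type is a positive combination of compact complex curves. The summands cannot cancel, so the support of $T$ contains $u_+(D)$ and $u_-(D)$. By the identity theorem, each of these images lies in one irreducible component. Both components contain the infinite set $\Gamma$, so they are the same curve $C$.

Let $\nu:\widetilde C\to C$ be the normalization. On the interior of $D$, the maps $u_\pm$ lift to a holomorphic map $\tilde u_+$ and an antiholomorphic map $\tilde u_-$. The cluster set of a lift at a boundary point is connected and lies in a finite fibre of $\nu$. So the lifts extend continuously to $D$.

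Neither of $u_\pm$ is constant on an arc of $\partial D$, since it would then be constant. So both restrict to homeomorphisms $\partial D\to\Gamma$, and $u_+=u_-\circ\sigma$ on $\partial D$ for an orientation preserving homeomorphism $\sigma$. As $\nu$ is injective away from a finite set, $\tilde u_+=\tilde u_-\circ\sigma$ on $\partial D$ by continuity.

Gluing the two discs by $\sigma$, with the orientation of the second reversed, gives a continuous map $S^2\to\widetilde C$. Choose a regular value of both lifts in $\tilde u_+(D)\setminus\nu^{-1}(\Gamma)$. All its preimages count positively, so the degree is positive. Hence $\widetilde C$ has genus zero.
\end{proof}

Now assume (L), and fix a smooth map $u_0\in\A$.

\begin{lem}\label{lem:integer}
For every $u\in\A$, the number $\deg u=(\Omega(u)-\Omega(u_0))/a$ is an integer. Smooth maps in $\A$ are homotopic if and only if they have the same degree, and every degree occurs.
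\end{lem}

\begin{proof}
Since $N$ is simply connected, obstruction theory identifies the homotopy classes of extensions of $\varphi$ with $H^2(\Sigma,\partial\Sigma;\pi_2(N))=\Z\ell$. Adding $\ell$ adds $a$ to $\Omega$. In case (D) this proves the lemma for smooth maps, and integrality follows for all maps by density.

In case (P), fix a smooth regular parametrization $\gamma$ of $\Gamma$. The trace of $u$ has the form $\gamma(\theta+\psi(\theta))$, with $\psi$ periodic and in $C^0\cap H^{1/2}$. Extend $\psi$ to a $W^{1,2}$ function on a collar $[0,1]\times S^1$ which vanishes at the other end, and attach the map $\gamma(\theta+\psi)$ to $u$. The collar takes values in $\Gamma$, so it contributes nothing to $\Omega$. This reduces integrality to case (D). For smooth maps, the boundary values $\gamma(\theta+s\psi(\theta))$, $0\le s\le1$, are weakly monotone, so the homotopy statement also reduces to case (D).
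\end{proof}

Let $m''(d)$ and $m'(d)$ be the infima of $E''$ and $E'$ over the maps of degree $d$ in $\A$. By \eqref{eq:split}, minimizing $E$, $E'$ or $E''$ in a fixed degree is the same problem.

\begin{lem}\label{lem:strict}
For all $d$ we have $m''(d+1)\le m''(d)$. The inequality is strict if $m''(d)$ is attained by a map which is not holomorphic. Likewise $m'(d-1)\le m'(d)$, with strict inequality if $m'(d)$ is attained by a map which is not antiholomorphic.
\end{lem}

\begin{proof}
Let $u$ have degree $d$. By approximation we may assume that it is smooth near an interior point $x$. Graft at $x$ a rational curve of class $\ell$ through $u(x)$. By Lemma \ref{lem:graft}, $u_r$ has degree $d+1$ and $E''(u_r)\le E''(u)+O(r^2)$. This gives the weak inequality.

Let $u$ be a minimizer which is not holomorphic. It is smooth by Lemma \ref{lem:regular}, so we can choose $x$ with $b=u_{\bar z}(x)\ne0$. By (L), there is a rational curve $f$ of class $\ell$ with $f(0)=u(x)$ such that the Hermitian product of $f'(0)$ and $b$ is not zero. Replace $f(\zeta)$ by $f(\lambda\zeta)$, with $\lambda\in\C^*$ chosen so that $v=f'(0)$ is the orthogonal projection of $b$ onto the complex line spanned by $f'(0)$. Then $v\neq0$ and $|b-v|^2=|b|^2-|v|^2$. Since $E''(u;D_r)=\pi r^2|b|^2+O(r^3)$, we obtain
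\[
m''(d+1)\le E''(u_r)=m''(d)-\pi r^2|v|^2+O(r^{5/2})<m''(d)
\]
for small $r$. The statements about $m'$ are the mirror forms.
\end{proof}

\begin{prop}\label{prop:attain}
Suppose that $\A$ contains no holomorphic map of degree less than $d$ and no antiholomorphic map of degree greater than $d$. Then the infimum of the energy in degree $d$ is attained.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:compact} to a minimizing sequence of degree $d$. We obtain $u\in\A$ with $E''(u)\le m''(d)$ and $E'(u)\le m'(d)$. Let $e=\deg u$. If $e<d$, then Lemma \ref{lem:strict} gives
\[
m''(e)\le E''(u)\le m''(d)\le m''(e+1)\le m''(e).
\]
So $u$ attains $m''(e)$ and $m''(e+1)=m''(e)$. By the strict part of Lemma \ref{lem:strict}, $u$ is holomorphic, which is excluded. If $e>d$, the same argument with $m'$ shows that $u$ is antiholomorphic, which is also excluded. Hence $e=d$ and $u$ is a minimizer.
\end{proof}

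\begin{proof}[\textbf{Proof of Theorem \ref{thm:degree}}]
We first check the uniqueness of holomorphic extensions. Near a boundary point, the difference of two of them in a chart is holomorphic and vanishes on an arc. So they agree near that point, and hence on $\Sigma$. The same holds for antiholomorphic extensions.

If $d_-\le d\le d_+$, a minimizing extension of degree $d$ exists by Proposition \ref{prop:attain} and Lemma \ref{lem:regular}. If $d>d_+$, then $0\le m''(d)\le m''(d_+)=0$ by Lemma \ref{lem:strict}. By the density of smooth maps, a minimizing extension of degree $d$ would have $E''=0$. It would then be a second holomorphic extension, which is impossible. The case $d<d_-$ is the mirror form.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:plateau}}]
For (1), Lemma \ref{lem:rational} shows that $\Gamma$ bounds no holomorphic disc or no antiholomorphic disc. By symmetry, assume the first. The maps $u_k$ of Proposition \ref{prop:seq} are minimal discs of least area in their homotopy classes, by Lemma \ref{lem:regular}. Their areas $E(u_k)\ge\Omega(u_k)$ tend to infinity. For large $k$ we have $E'(u_k)>E''(u_k)>0$, so they are neither holomorphic nor antiholomorphic.

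Part (2) follows from Proposition \ref{prop:attain} and Lemmas \ref{lem:regular} and \ref{lem:integer}.
\end{proof}

\section{Neck analysis: uniqueness for non-K\"ahler metrics}\label{sec:neck}

In this section we prove Theorem \ref{thm:counter}. A long harmonic cylinder of small energy can follow a geodesic of positive length; see \cite{Pa,CT}. Its speed is governed by the Pohozaev constant $\int(|u_s|^2-|u_\theta|^2)\,d\theta$, which vanishes when the cylinder lies in a disc. The next lemma is a form of this observation which requires no bound on the total energy. Its proof uses the classical device of adding flat components to make a harmonic map conformal; see \cite{Sc}.

\begin{lem}\label{lem:neck}
Let $N$ be any closed Riemannian manifold. There are $\rho_0,c_0>0$ with the following property. Let $p\in N$ and $0<\rho\le\rho_0$, and let $u:D\to N$ be a smooth harmonic map with $u(\partial D)\subset B_\rho(p)$ and
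\begin{equation}\label{eq:neckhyp}
\int_{\partial D}|u_\theta|^2d\theta+E\big(u;u^{-1}(B_{3\rho}(p))\big)<\varepsilon:=c_0\rho^2 .
\end{equation}
Then $u(D)\subset B_{2\rho}(p)$.
\end{lem}

\begin{proof}
\textbf{Step 1: the Hopf differential is small.} The function
\[
\Phi=\tfrac14\big(|u_x|^2-|u_y|^2-2i\langle u_x,u_y\rangle\big)
\]
is holomorphic, and $|\Phi|\le\frac14|\nabla u|^2$. In polar coordinates,
\[
4\,\mathrm{Re}(z^2\Phi)=r^2|u_r|^2-|u_\theta|^2 .
\]
Since $z^2\Phi$ vanishes at the origin, the mean value property gives the Pohozaev identity $\int_{\partial D}|u_r|^2=\int_{\partial D}|u_\theta|^2$. Hence $\int_{\partial D}|\Phi|\,d\theta\le\varepsilon/2$. Carleman's inequality for holomorphic functions \cite{Car} now yields
\[
\int_D|\Phi|^2dxdy\le\frac1{4\pi}\Big(\int_{\partial D}|\Phi|\,d\theta\Big)^2\le\frac{\varepsilon^2}{16\pi}.
\]

\textbf{Step 2: a conformal lift.} Let $G$ be holomorphic on $D$ with $G'=-\Phi$, and put
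\[
w=\sqrt\varepsilon\,z+\frac{\overline{G}}{\sqrt\varepsilon}:D\to\C .
\]
This map is harmonic, and its Hopf differential is $\partial_zw\,\partial_z\bar w=-\Phi$. Its energy is
\[
E(w)=\pi\varepsilon+\frac1\varepsilon\int_D|\Phi|^2dxdy<4\varepsilon .
\]
Therefore $U=(u,w):D\to N\times\C$ is harmonic and conformal. It is an immersion because $\partial_zw\ne0$.

\textbf{Step 3: monotonicity.} By the monotonicity formula for minimal surfaces, there are $\rho_0,c_1>0$, depending only on $N$, such that the following holds for $\rho\le\rho_0$. A compact immersed minimal surface in $N\times\C$ which passes through the centre of a ball of radius $\rho$, and has no boundary in that ball, has area at least $c_1\rho^2$ in it. Put $c_0=c_1/5$.

If the conclusion fails, there is $z_0\in D$ with $\dist(u(z_0),p)=2\rho$. Let $B\subset N\times\C$ be the open ball of radius $\rho$ about $U(z_0)$. Its projection to $N$ lies in $B_{3\rho}(p)\setminus B_\rho(p)$, so $B$ does not meet $U(\partial D)$. Then
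\[
c_1\rho^2\le E\big(U;U^{-1}(B)\big)\le E\big(u;u^{-1}(B_{3\rho}(p))\big)+E(w)<5\varepsilon=c_1\rho^2,
\]
a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:counter}}]
We write $E$ and $\tilde E$ for the energies of $h$ and $\tilde h$. The functional $\Omega$ is defined by the K\"ahler form of $h$, and $a$ is the area of $\Lambda$ for either metric. Balls and distances refer to $\tilde h$.

Fix $\kappa>0$ and $\rho\le\rho_0$ so small that $h\le(1-\kappa)\tilde h$ on $B_{3\rho}(p)$. We also require $B_{3\rho}(p)$ to be a regular ball: it is disjoint from the cut locus of $p$, and its radius is less than $\pi/(2\sqrt K)$, where $K>0$ bounds the sectional curvature from above. By J\"ager--Kaul \cite{JK}, two harmonic maps into such a ball with the same boundary values coincide.

Let $\varphi$ satisfy \eqref{eq:small} with $\delta<\rho^2$. Let $u_0$ be its Euclidean harmonic extension in normal coordinates at $p$. Expanding in Fourier series gives
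\begin{equation}\label{eq:u0}
|\Omega(u_0)|\le E(u_0)\le\tilde E(u_0)\le C\int_{\partial D}|\varphi_\theta|^2d\theta\le C\delta .
\end{equation}
We measure degrees relative to $u_0$. Let $u$ be a minimizing harmonic extension for $\tilde h$, of any degree $d$.

We first claim that
\begin{equation}\label{eq:upper}
\tilde E(u)\le\tilde E(u_0)+|d|a .
\end{equation}
Let $f:\CP^1\to\Lambda$ be a holomorphic or antiholomorphic map of degree $d$, constant if $d=0$. Its energy is $|d|a$. At arbitrarily small cost in energy, change $u_0$ by a homotopy so that it is constant on a small disc $D_r$, and change $f$ so that it is constant outside a large disc $D_R$. Let $c:[0,1]\to\CP^n$ be a geodesic of length $l$ from the first constant to the second. Redefine $u_0$ on $D_r$ as
\[
c\big(T^{-1}\log(r/|z|)\big)\ \text{ for } re^{-T}\le|z|\le r,\qquad
f\big(Re^{T}z/r\big)\ \text{ for }|z|\le re^{-T}.
\]
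The resulting map has degree $d$, and the neck has energy $\pi l^2/T$. Letting $T\to\infty$ proves \eqref{eq:upper}.

On the other hand, \eqref{eq:split} and \eqref{eq:u0} give
\[
E(u)\ge|\Omega(u)|\ge|d|a-\tilde E(u_0).
\]
Subtract this from \eqref{eq:upper}. Since $\tilde h\ge h$ everywhere, we obtain
\[
\kappa\,\tilde E\big(u;u^{-1}(B_{3\rho}(p))\big)\le\tilde E(u)-E(u)\le2\tilde E(u_0)\le2C\delta .
\]
This bound does not depend on $d$. Choose $\delta$ so small that $(1+2C/\kappa)\delta<c_0\rho^2$. Then \eqref{eq:neckhyp} holds for the metric $\tilde h$, and Lemma \ref{lem:neck} gives $u(D)\subset B_{2\rho}(p)$.

Thus all minimizing extensions take values in a regular ball, and there is at most one. One exists by Morrey's theorem \cite{Mo}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeC} V. Benci and J.-M. Coron, \emph{The Dirichlet problem for harmonic maps from the disk into the Euclidean $n$-sphere}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985), 119--141.

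\bibitem{BC} H. Brezis and J.-M. Coron, \emph{Large solutions for harmonic maps in two dimensions}, Comm. Math. Phys. \textbf{92} (1983), 203--215.

\bibitem{Ca} F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 539--545.

\bibitem{Car} T. Carleman, \emph{Zur Theorie der Minimalfl\"achen}, Math. Z. \textbf{9} (1921), 154--160.

\bibitem{CT} J. Chen and G. Tian, \emph{Compactification of moduli space of harmonic mappings}, Comment. Math. Helv. \textbf{74} (1999), 201--237.

\bibitem{Do} S. K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. \textbf{3} (1993), 179--200.

\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem{DK} F. Duzaar and E. Kuwert, \emph{Minimization of conformally invariant energies in homotopy classes}, Calc. Var. Partial Differential Equations \textbf{6} (1998), 285--313.

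\bibitem{GH} M. Giaquinta and S. Hildebrandt, \emph{A priori estimates for harmonic mappings}, J. Reine Angew. Math. \textbf{336} (1982), 124--164.

\bibitem{Go} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

\bibitem{GHHLW} Q. Guo, X. Huang, Y. C. Huang, F. Lin and J. Wei, \emph{On Brezis Open Problem 3.1}, arXiv:2606.08648.

\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. \textbf{163} (2006), 171--190.

\bibitem{HH} E. Heinz and S. Hildebrandt, \emph{Some remarks on minimal surfaces in Riemannian manifolds}, Comm. Pure Appl. Math. \textbf{23} (1970), 371--377.

\bibitem{He} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991), 591--596.

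\bibitem{HW} W. Hu and P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem{IM} T. Isobe and A. Marini, \emph{On topologically distinct solutions of the Dirichlet problem for Yang--Mills connections}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 345--358.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math. \textbf{28} (1979), 269--291.

\bibitem{JW} M. Ji and G. Y. Wang, \emph{Minimal surfaces in Riemannian manifolds}, Mem. Amer. Math. Soc. \textbf{104} (1993), no. 495.

\bibitem{J} J. Jost, \emph{The Dirichlet problem for harmonic maps from a surface with boundary onto a $2$-sphere with nonconstant boundary values}, J. Differential Geom. \textbf{19} (1984), 393--401.

\bibitem{Ki} J. R. King, \emph{The currents defined by analytic varieties}, Acta Math. \textbf{127} (1971), 185--220.

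\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem{K} E. Kuwert, \emph{Minimizing the energy of maps from a surface into a $2$-sphere with prescribed degree and boundary values}, Manuscripta Math. \textbf{83} (1994), 31--38.

\bibitem{L1} L. Lemaire, \emph{Applications harmoniques de surfaces riemanniennes}, J. Differential Geom. \textbf{13} (1978), 51--78.

\bibitem{L2} L. Lemaire, \emph{Boundary value problems for harmonic and minimal maps of surfaces into manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{9} (1982), 91--103.

\bibitem{Mo} C. B. Morrey, \emph{The problem of Plateau on a Riemannian manifold}, Ann. of Math. \textbf{49} (1948), 807--851.

\bibitem{Pa} T. H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. \textbf{44} (1996), 595--633.

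\bibitem{Q1} J. Qing, \emph{Remark on the Dirichlet problem for harmonic maps from the disc into the $2$-sphere}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{122} (1992), 63--67.

\bibitem{Q2} J. Qing, \emph{Boundary regularity of weakly harmonic maps from surfaces}, J. Funct. Anal. \textbf{114} (1993), 458--466.

\bibitem{Sc} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, Seminar on nonlinear partial differential equations, Math. Sci. Res. Inst. Publ. 2, Springer, New York, 1984, 321--358.

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{So} A. Soyeur, \emph{The Dirichlet problem for harmonic maps from the disc into the $2$-sphere}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{113} (1989), 229--234.

\bibitem{St} M. Struwe, \emph{Plateau's problem and the calculus of variations}, Mathematical Notes 35, Princeton University Press, 1988.

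\end{thebibliography}

\end{document}
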